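\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pu}{\mathbb{P}}
\newcommand{\Vol}{\textup{Vol}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\textup{Id}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title[A Dvoretzky theorem for the isotropy constant]
{A proportional Dvoretzky theorem for the isotropy constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every convex body in $\R^n$ has a section of dimension at least $e^{-C/\varepsilon}n$ whose isotropy constant is at most $1+\varepsilon$ times that of the Euclidean ball. The cube shows that the dependence on $\varepsilon$ is optimal.
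\end{abstract}

\maketitle

\section{Introduction}

Among convex bodies of a given dimension, the Euclidean ball has the smallest isotropy constant (the definition is recalled below). Klartag and Lehec \cite{KL} proved that this constant is bounded above independently of the dimension, and a recent preprint \cite{O} shows that the simplex has the largest one. In this paper we determine how close to the minimum one can get by passing to a section of large dimension. \medskip

Before \cite{KL}, much work went into bounding the isotropy constant of sections and projections of particular bodies. Klartag and Kozma \cite{KK} treated Gaussian polytopes. Alonso-Guti\'errez, Bastero, Bernu\'es and Wolff \cite{ABBW} obtained the bound $C\sqrt{n/d}$ for all $d$-dimensional projections of $B_1^n$ and of the $n$-dimensional simplex, and the bound $C$ for most of them. These estimates carry unspecified constants, as do the consequences of V.~Milman's $M$-ellipsoid theorem for sections of proportional dimension (see \cite{P}). Dvoretzky's theorem gives sections of any body with an almost minimal isotropy constant, but in general only in dimension of order $\log n$. \medskip

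Our main result (Theorem~\ref{main}) is that for every convex body $K\subset\R^n$ with the origin in its interior, and every $1\le d\le cn$, there is a subspace $E$ of dimension $k\ge d$ with
$$
L_{K\cap E}\le\Big(1+\frac{C}{\log(n/d)}\Big)L_{B_2^k}.
$$
No symmetry is assumed. The same section has outer volume ratio close to $1$. The rate $1/\log(n/d)$ is optimal (Corollary~\ref{optimal}). \medskip

The paper is organized as follows. Section 2 contains the main new tool (Proposition~\ref{peaks}). It says that a random vector with small covariance matrix can be averaged so as to become much shorter, while keeping a fixed fraction of its maximal correlation with a Gaussian vector. This is a dimension-free statement in the spirit of the multiple peaks phenomenon of Chatterjee \cite{C}. The proof uses Eldan's stochastic localization \cite{E}, with a control adapted to the problem, and the description of Gaussian suprema by mutual information found by Liu \cite{L} and Zadik \cite{Z}. \medskip

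In Section 3 we deduce that, for each small $\lambda$, every convex body has a position in which a contraction by a numerical factor takes its Gaussian measure from above $e^{-5\lambda n}$ to below $e^{-c\lambda^{6/7}n}$ (Proposition~\ref{threshold}). The position is a relative of Bobkov's maximal Gaussian measure position \cite{B}. The closest earlier results are Pisier's regular $M$-positions \cite{P} and their optimal form, due to Paouris and Pathak \cite{PP} (see also Bizeul \cite{Bi}). They compare each scale with the volume of the body, and over the same range of measures they allow a factor of order $\sqrt{\log(1/\lambda)}$. Such a factor would cost $\log\log(n/d)$ in our main estimate. \medskip

The main theorem is proved in Section 4, by averaging over dimensions and over subspaces. Section 5 gives the dual statement: every symmetric convex body has projections of proportional dimension whose volume ratio and isotropy constant are almost minimal (Theorem~\ref{projections}). We do not claim that the rates obtained there, or the rate for the outer volume ratio, are optimal. \medskip

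In the last section we bound the isotropy constant of a polytope from below in terms of its number of facets (Theorem~\ref{facets}). This complements the upper bounds of \cite{ABBW} and shows that the main theorem is sharp. \medskip

For a convex body $K\subset\R^n$ whose uniform distribution has covariance matrix $\Sigma$, the \emph{isotropy constant} is the affine invariant $L_K=(\det\Sigma)^{1/2n}\Vol_n(K)^{-1/n}$. It satisfies \cite{MP}
\begin{equation}\label{MP}
nL_K^2\le\frac1{\Vol_n(K)^{1+2/n}}\int_K|x|^2\,dx,
\end{equation}
with equality for the unit ball $B_2^n$, whose volume we denote by $\kappa_n$. The support function of $K$ is $h_K$.

The standard Gaussian measure is $\gamma$, and $G,N$ are random vectors with this law. We write $I(\cdot\,;\cdot)$ for mutual information and $h(\cdot)$ for differential entropy. The notation $\bar Z\prec Z$ means that $\E f(\bar Z)\le\E f(Z)$ for all convex $f$. We use the Donsker--Varadhan inequality $\int U\,d\mu\le D(\mu\|\nu)+\log\int e^U\,d\nu$, where $D(\cdot\|\cdot)$ is relative entropy. The letters $c,C$ denote positive numerical constants, which may change from line to line.

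\section{Random vectors with small covariance}

For a square integrable random vector $Z$ in $\R^n$ put
$$
\T(Z)=\sup\E\langle Z,G\rangle,
$$
where the supremum is over all couplings of $Z$ with a standard Gaussian vector $G$.

\begin{proposition}\label{peaks}
There is a numerical constant $\lambda_0>0$ with the following property. Let $0<\lambda\le\lambda_0$ and $w>0$, and let $Z$ be a centered random vector in $\R^n$ such that
$$
\Cov Z\le\lambda\,\Id,\qquad \E|Z|^2\le w\le\T(Z).
$$
Then there is a random vector $\bar Z\prec Z$ such that
$$
\E|\bar Z|^2\le C\lambda^{1/7}w,\qquad \T(\bar Z)\ge cw.
$$
\end{proposition}

We first express $\T$ through a Gaussian channel. With $N$ independent of $Z$, let
$$
I_Z(s)=I(Z;sZ+N),\qquad M_Z(s)=\E\big|Z-\E[Z\,|\,sZ+N]\big|^2 .
$$
The function $M_Z$ is non-increasing, and $I_Z(s)=\int_0^s vM_Z(v)\,dv$ by the identity of Guo, Shamai and Verd\'u \cite{GSV}. In particular $s^2M_Z(s)\le2I_Z(s)$, and we may define
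$$
\Theta(Z)=\int_0^\infty M_Z(s)\,ds=\int_0^\infty\frac{I_Z(s)}{s^2}\,ds .
$$
The next lemma is not new: see \cite{L,Z} and the recent preprint \cite{IE}. We include a short proof.

\begin{lemma}\label{area}
If $Z$ takes finitely many values, then $\frac12\Theta(Z)\le\T(Z)\le\Theta(Z)$.
\end{lemma}

\begin{proof}
The function $F(\sigma)=\T(Z+\sigma N)$ is a supremum of affine functions of $\sigma$, so it is convex. For $\sigma>0$ let $Y=Z+\sigma N$, and let $\nabla\varphi$ be the Brenier map from the law of $Y$ to $\gamma$. The coupling $G=\nabla\varphi(Y)$ is optimal, so $F'(\sigma)=\E\langle N,G\rangle$ for almost every $\sigma$. Also
$$
0\le F(\sigma)-\sigma n=\E\langle Z,G-N\rangle-\frac\sigma2\E|G-N|^2\le\frac{\E|Z|^2}{2\sigma}.
$$
Hence $\T(Z)=\int_0^\infty(n-F'(\sigma))\,d\sigma$. Since $G$ is a function of $Y$,
$$
n-F'(\sigma)=\tfrac12\E|N-G|^2\ge\tfrac12\E\big|N-\E[N|Y]\big|^2=\frac{M_Z(1/\sigma)}{2\sigma^2}.
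$$
In the other direction, we integrate by parts in $N$, discard the singular part of $\Delta\varphi$, and use the Monge--Amp\`ere equation for the Alexandrov Hessian \cite[Ch.~11]{V}:
\[
\begin{split}
F'(\sigma)\ge\E\tr\big(\sigma D^2\varphi(Y)\big)&\ge n+\E\log\det\big(\sigma D^2\varphi(Y)\big)\\
&=n+h(\sigma G)-h(Y)=n-I_Z(1/\sigma).
\end{split}
\]
Integration in $\sigma$ gives both inequalities.
\end{proof}

\noindent\emph{Proof of Proposition~\ref{peaks}.}
The functional $\T$ is continuous in $L^2$. Replacing $Z$ by its conditional expectation on a large finite $\sigma$-algebra, we may assume that its law $\mu$ has finite support, at the price of weakening the last hypothesis to $\T(Z)\ge w/2$. Thus $\Theta(Z)\ge w/2$. Put $J=\lfloor\lambda^{-1/7}\rfloor$, and choose $\lambda_0$ so that $J\ge384$. It is enough to find $\bar Z\prec Z$ with $\E|\bar Z|^2\le2w/J$ and $\T(\bar Z)\ge cw$.\medskip

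Suppose first that $\int_0^{J/2}M_Z\le w/4$. Then
$$
M_Z(J/2)\le\frac w{2J},\qquad \int_{J/2}^\infty M_Z\ge\frac w4 .
$$
Let $Y=\frac J2Z+N$. Conditionally on $Y$, couple $Z$ optimally with a standard Gaussian vector $G$; this can be done measurably \cite[Cor.~5.22]{V}. Then $G$ is independent of $Y$. Two independent observations of strengths $J/2$ and $s$ are equivalent to one of strength $\sqrt{J^2/4+s^2}$. So Lemma~\ref{area}, applied to the conditional laws, gives
$$
\E\langle Z,G\rangle\ge\frac12\int_0^\infty M_Z\big(\sqrt{J^2/4+s^2}\big)\,ds\ge\frac w8 .
$$
Take $\bar Z=\E[Z|G]$. It has the same correlation with $G$ as $Z$. It also equals $\E\big[Z-\E[Z|Y]\,\big|\,G\big]$, so $\E|\bar Z|^2\le M_Z(J/2)$. This settles the first case.\medskip

From now on $\int_0^{J/2}M_Z>w/4$. For every $S>0$,
$$
\int_0^SM_Z=\int_0^S\frac{I_Z(s)}{s^2}\,ds+\frac{I_Z(S)}S\le2\int_0^{2S}\frac{I_Z(s)}{s^2}\,ds .
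$$
Since $I_Z(s)\le s^2w/2$, it follows that
\begin{equation}\label{coarse}
\int_{1/8}^{J}\frac{I_Z(s)}{s^2}\,ds\ge\frac w{16}.
\end{equation}
We shall construct two sums of $J$ copies of $Z$, one of dependent copies and one of independent copies, and show that one of them has a large $\Theta$.\medskip

\noindent\emph{Step 1: a controlled localization.}
Put $T=J^2$ and $u=J^{-6}$. Let $(B_t)_{t\le T}$ be a Brownian motion in $\R^n$ with natural filtration $(\F_t)$. Define probability densities $\pi_t$ with respect to $\mu$ by
$$
\pi_0=1,\qquad d\pi_t(z)=\pi_t(z)\langle C_t(z-a_t),dB_t\rangle,\qquad C_t=(\Id+\Sigma_t/u)^{-1},
$$
where $a_t$ and $\Sigma_t$ are the mean and the covariance of $\pi_t\mu$. This is a finite-dimensional equation with smooth coefficients on the simplex of probability densities. It has a global strong solution, and each $\pi_t(z)$ is a positive bounded martingale. In particular $\E\Sigma_t\le\Cov Z$. Since $da_t=\Sigma_tC_t\,dB_t$ and $(\Sigma_tC_t)^2\le u\Sigma_t$,
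\begin{equation}\label{aT}
\E|a_T|^2\le uTw .
\end{equation}
Let
$$
e(t)=\E\tr(C_t^2\Sigma_t),\qquad A(s)=\int_0^{s^2}e(t)\,dt\qquad(s\le J).
$$

Given $\F_T$, draw $Z_1,\dots,Z_J$ independently from $\pi_T\mu$, and put $\rho=\sum_jZ_j$. Each $Z_j$ has law $\mu$, and its conditional law given $\F_t$ is $\pi_t\mu$. Let $\rho'$ be a sum of $J$ independent copies of $Z$. Then $\rho/J\prec Z$ and $\rho'/J\prec Z$. By (\ref{aT}), both averages have second moment at most $2w/J$.\medskip

\noindent\emph{Step 2: the dependent sum.} We claim that
\begin{equation}\label{dependent}
JA(s)\le6I_\rho(s)+2w\qquad(s\le J).
\end{equation}
Write $b_t^j=C_t(Z_j-a_t)$ and $b_t=\sum_jb_t^j=C_t(\rho-Ja_t)$. Then $\E|b_t^j|^2=e(t)$, and for $i\ne j$,
\begin{equation}\label{cross}
0\le\E\langle b_t^i,b_t^j\rangle=\E|C_t(a_T-a_t)|^2\le uTw .
\end{equation}

The joint law of $(Z_1,\dots,Z_J,B)$ has the bounded density $\Lambda=\prod_j\pi_T(z_j)$ with respect to the product of $\mu^{\otimes J}$ and Wiener measure. Let $\Lambda_0$ be the density of $(Z_1,\dots,Z_J)$ with respect to $\mu^{\otimes J}$. By martingale representation and Girsanov's theorem, conditionally on $(Z_1,\dots,Z_J)$ the process $B$ is a Brownian motion plus $\int\beta_t\,dt$, for an adapted drift $\beta$ with
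$$
\E\log\Lambda=\E\log\Lambda_0+\frac12\E\int_0^T|\beta_t|^2\,dt .
$$
Here $\E\log\Lambda_0\ge0$, because it is a relative entropy. On the other hand, the equation for $\pi_t$ gives
$$
\E\log\Lambda=\E\int_0^T\Big(\langle b_t,\beta_t\rangle-\frac12\sum_j|b_t^j|^2\Big)dt .
$$
Comparing the two expressions and using (\ref{cross}), we obtain
\begin{equation}\label{drift}
\E\int_0^T|\beta_t-b_t|^2\,dt\le\sum_{i\neq j}\E\int_0^T\langle b_t^i,b_t^j\rangle\,dt\le J^2T^2uw=w .
\end{equation}

Let $Y=s\rho+N$, with $N$ independent of everything else, and let $\hat b_t=\E[b_t\,|\,Y,\F_t]$. This is a bounded non-anticipating functional of $(Y,B)$. Under the product of the laws of $Y$ and $B$, the exponential of
$$
U=\frac12\int_0^{s^2}\langle\hat b_t,dB_t\rangle-\frac18\int_0^{s^2}|\hat b_t|^2\,dt
$$
has mean $1$. Hence $I_\rho(s)\ge I(Y;B)\ge\E U$, by data processing and the Donsker--Varadhan inequality. Since $\E\langle\hat b_t,b_t\rangle=\E|\hat b_t|^2$,
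\[
\begin{split}
\E U&=\E\int_0^{s^2}\Big(\frac38|\hat b_t|^2+\frac12\langle\hat b_t,\beta_t-b_t\rangle\Big)dt\\
&\ge\frac14\E\int_0^{s^2}|\hat b_t|^2\,dt-\frac w2,
\end{split}
\]
where we used (\ref{drift}). Finally, $\E|b_t|^2\ge Je(t)$ by (\ref{cross}), and $\E|b_t-\hat b_t|^2\le M_\rho(s)$ because $\|C_t\|\le1$. Therefore
$$
JA(s)\le4I_\rho(s)+2w+s^2M_\rho(s),
$$
and (\ref{dependent}) follows.\medskip

\noindent\emph{Step 3: the independent sum.}
Fix $t\le T$ and $v>0$, and put $D=\Id-C_t^2$. We have $0\le D\le\Id$ and $D\le2\Sigma_t/u$, so
$$
\E D\le\frac{2\lambda}u\,\Id\le\frac2J\,\Id .
$$
Identify $Z$ with $Z_1$, take $N$ independent of $(Z,B)$, and let $\zeta=Z-\E[Z\,|\,\F_t,vZ+N]$. We claim that
\begin{equation}\label{independent}
m:=\E\langle D\zeta,\zeta\rangle\le\frac3JM_{\rho'}(v).
\end{equation}

Take $J$ independent copies $(Z'_j,B^j)$ of $(Z,B)$, so that $\rho'=\sum_jZ_j'$. Form the corresponding $D_j$ and $\zeta_j$ using \emph{the same} vector $N$ for all $j$. Put $Y=v\rho'+N$ and $\xi=\sum_jD_j\zeta_j$. By independence, $\zeta_j$ is the error in estimating $Z'_j$ from $Y$, the path $B^j$ up to time $t$, and all the other copies. So $D_j\zeta_j$ is orthogonal to every function of these data, and
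$$
\E\big\langle\rho'-\E[\rho'|Y],\xi\big\rangle=\sum_j\E\langle\zeta_j,D_j\zeta_j\rangle=Jm .
$$
Given $N$, the vectors $D_j\zeta_j$ are independent and identically distributed. Since $D$ is independent of $N$, the Cauchy--Schwarz inequality gives
$$
\big|\E[D\zeta|N]\big|^2\le\|\E D\|\;\E[\langle D\zeta,\zeta\rangle|N].
$$
Thus $\E|\xi|^2\le Jm+J^2(2/J)m=3Jm$. It follows that $(Jm)^2\le3Jm\,M_{\rho'}(v)$, which is (\ref{independent}).\medskip

\noindent\emph{Step 4: conclusion.}
Let $s\le J$ and $t=s^2$. We have $I(Z;\F_t)=\E\log\pi_t(Z)=\frac12A(s)$. In the notation of Step 3,
$$
\E|\zeta|^2=\E|C_t\zeta|^2+m\le e(t)+\frac3JM_{\rho'}(v).
$$
The chain rule and the identity of \cite{GSV}, applied conditionally on $\F_t$, now yield
\[
\begin{split}
I_Z(s)&\le I(Z;\F_t)+I(Z;sZ+N\,|\,\F_t)\\
&\le\frac12A(s)+\frac{s^2}2e(s^2)+\frac3JI_{\rho'}(s).
\end{split}
\]
The middle term equals $sA'(s)/4$. We insert this bound in (\ref{coarse}), integrate by parts, and use (\ref{dependent}) and the monotonicity of $I_\rho$:
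\[
\begin{split}
\frac w{16}&\le\frac34\Big(\int_{1/8}^J\frac{A(s)}{s^2}\,ds+\frac{A(J)}J\Big)+\frac3J\Theta(\rho')\\
&\le\frac3{4J}\big(6\Theta(\rho)+16w\big)+\frac3J\Theta(\rho').
\end{split}
\]
Since $J\ge384$, one of $\Theta(\rho)$ and $\Theta(\rho')$ is at least $Jw/240$. By Lemma~\ref{area}, the corresponding average $\bar Z=\rho/J$ or $\bar Z=\rho'/J$ has $\T(\bar Z)\ge w/480$.
\hfill$\Box$

\section{Gaussian measure of the dilates of a convex body}

\begin{proposition}\label{threshold}
Let $K\subset\R^n$ be a convex body with the origin in its interior, and let $0<\lambda\le\lambda_0$. Then $K$ has a linear image $K'$ such that
$$
\gamma(3K')\ge e^{-5\lambda n}\qquad\text{and}\qquad\gamma(cK')\le e^{-c\lambda^{6/7}n}.
$$
\end{proposition}

Let $p$ be the nearest point map onto $K$, and put $r(x)=x-p(x)$ and $H=Dr$. Both $p$ and $r$ are $1$-Lipschitz gradients of convex functions, so $H$ exists almost everywhere and $0\le H\le\Id$. Since $0\in K$,
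\begin{equation}\label{support}
0\le h_K(r(x))=\langle r(x),x\rangle-|r(x)|^2 .
\end{equation}
Gaussian integration by parts gives $\E H(G)=\E\, r(G)\otimes G$.

\begin{lemma}\label{position}
For every $0<\lambda<1$ there is a linear image of $K$ for which $\E H(G)=\lambda\,\Id$. In this position,
$$
\Cov r(G)\le\lambda\,\Id,\qquad \E|r(G)|^2+\E h_K(r(G))=\lambda n,\qquad|\E r(G)|^2\le\lambda^2n .
$$
\end{lemma}

\begin{proof}
Assume $aB_2^n\subset K\subset bB_2^n$. For a symmetric matrix $S$, let $Q(S)$ be the matrix $\E\, r(G)\otimes G$ of the body $e^SK$. It depends continuously on $S$ and satisfies $0\le Q(S)\le\Id$.

Let $v$ be a unit eigenvector of $S$ with eigenvalue $s$. Since $|\langle p,v\rangle|\le be^s$, we have $\langle Q(S)v,v\rangle\ge1-be^s$. Since $\pm ae^sv\in e^SK$, relation (\ref{support}) gives $\E|\langle r(G),v\rangle|\le ne^{-s}/a$. As $|r(G)|\le|G|$, it follows that
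$$
\langle Q(S)v,v\rangle\le\big(ne^{-s}\,\E|G|^3/a\big)^{1/2}.
$$
So $\langle Q(S)v,v\rangle$ tends to $1$ as $s\to-\infty$ and to $0$ as $s\to+\infty$, uniformly in $S$. Hence $\tr\big((Q(S)-\lambda\,\Id)S\big)<0$ when $\|S\|$ is large. By Brouwer's theorem, $Q(S)=\lambda\,\Id$ for some $S$.

In this position, the bound on the covariance follows from the Gaussian Poincar\'e inequality and $H^2\le H$. The second relation follows from (\ref{support}). For the third, note that $r(x+tr(x))=(1+t)r(x)$ for $t\ge0$, so $Hr=r$ almost everywhere. Thus $\langle r,v\rangle^2\le|r|^2\langle Hv,v\rangle$, and for a unit vector $v$,
$$
\big(\E\langle r(G),v\rangle\big)^2\le\E|r(G)|^2\;\E\langle H(G)v,v\rangle\le\lambda^2n .\qedhere
$$
\end{proof}

The change of variables in the next lemma is modelled on Rioul's proof of the entropy power inequality \cite{R}.

\begin{lemma}\label{lower}
If $\E H(G)=\lambda\,\Id$ with $\lambda\le1/5$, then $\gamma(3K)\ge e^{-5\lambda n}$.
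\end{lemma}

\begin{proof}
Let $G_1,G_2,\dots$ be independent standard Gaussian vectors, and put $H_j=H(G_j)$ and $G=\sum_j2^{-j/2}G_j$. The sequence $\xi_j=G_j-2^{-j/2}G$ is independent of $G$. For fixed $(\xi_j)$, the map
$$
\Phi(x)=\sum_{j\ge1}2^{-j/2}p(2^{-j/2}x+\xi_j)
$$
is the Lipschitz gradient of a convex function, with values in $3K$. It is injective on the set where $D\Phi$ exists and is invertible. By the area formula and Jensen's inequality,
$$
\log\gamma(3K)\ge\tfrac12\E\big(|G|^2-|\Phi(G)|^2\big)+\E\log\det\Big(\Id-\sum_j2^{-j}H_j\Big).
$$
We have $\Phi(G)=\sum_j2^{-j/2}p(G_j)$ and $\E p(G)=-\E r(G)$. So $\E|\Phi(G)|^2\le n+9\lambda^2n$ by Lemma~\ref{position}, and the first term is at least $-\lambda n$.

For the second term put $A_j=\Id-\sum_{i\le j}2^{-i}H_i$, so that $A_j\ge2^{-j}\Id$. The matrix $X_j=2^{-j}A_{j-1}^{-1/2}H_jA_{j-1}^{-1/2}$ lies between $0$ and $\frac12\Id$. Hence $(\Id-X_j)^{-1}\le\Id+2X_j$ and $-\log\det(\Id-X_j)\le2\tr X_j$. Taking expectations in $H_j$ first, we get
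\begin{align*}
\E\tr A_j^{-1}&\le\E\tr A_{j-1}^{-1}+2^{1-j}\lambda\,\E\tr A_{j-1}^{-2}\le(1+\lambda)\E\tr A_{j-1}^{-1},\\
\E\log\frac{\det A_{j-1}}{\det A_j}&\le2^{1-j}\lambda\,\E\tr A_{j-1}^{-1}\le\lambda n\Big(\frac{1+\lambda}2\Big)^{j-1}.
\end{align*}
The sum of the last bounds over $j\ge1$ is at most $4\lambda n$.
\end{proof}

\noindent\emph{Proof of Proposition~\ref{threshold}.}
Put $K$ in the position of Lemma~\ref{position}. The first inequality is Lemma~\ref{lower}.

For the second, apply Proposition~\ref{peaks} to $Z=r(G)-\E r(G)$ with $w=\lambda n$; note that $\T(Z)\ge\E\langle r(G),G\rangle=w$. The vector $V=\bar Z+\E r(G)$ satisfies $V\prec r(G)$. Therefore, for a numerical constant $c_0>0$,
$$
\E h_K(V)\le\lambda n,\qquad\E|V|^2\le C\lambda^{8/7}n,\qquad\T(V)\ge c_0\lambda n .
$$
For all $x,z\in\R^n$ and $t>0$ we have $\frac12\dist(x,tK)^2\ge\langle z,x\rangle-th_K(z)-\frac12|z|^2$. Couple $V$ optimally with a standard Gaussian vector $G$, and take $x=G$, $z=\alpha V$, $t=c_0/2$. Optimizing over $\alpha>0$ gives
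$$
\tfrac12\E\dist(G,tK)^2\ge\sup_{\alpha>0}\big(\tfrac12\alpha c_0\lambda n-C\alpha^2\lambda^{8/7}n\big)\ge c\lambda^{6/7}n .
$$
By Talagrand's transportation inequality \cite{T}, applied to $\gamma$ conditioned on $tK$, the left-hand side is at most $-\log\gamma(tK)$.
\hfill$\Box$

\section{Isotropy constant of sections}

\begin{theorem}\label{main}
Let $K\subset\R^n$ be a convex body with the origin in its interior. Let $1\le d\le cn$ and $\ell=\log(n/d)$. There is a linear subspace $E$ of dimension $k\ge d$ such that
\begin{enumerate}
\item[(a)] $L_{K\cap E}\le\big(1+C/\ell\big)L_{B_2^k}$;
\item[(b)] $K\cap E$ is contained in a centered ellipsoid $\mathcal E\subset E$ with
$$
\Big(\frac{\Vol_k(\mathcal E)}{\Vol_k(K\cap E)}\Big)^{1/k}\le1+C\,\frac{\log\ell}\ell .
$$
\end{enumerate}
\end{theorem}

\begin{proof}
The statement is invariant under linear maps, and $\ell$ is larger than any numerical constant we need. Put $\delta=\ell^{-1}\log\ell$ and $d_1=de^{\ell/8}$. Let $\varrho$ be the radial function of $K$, and $\sigma$ the uniform probability on $S^{n-1}$.

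Apply Proposition~\ref{threshold} with $\lambda=d/(10n)$. The vector $G/|G|$ is independent of $|G|$, and
$$
\Pu\{|G|<\sqrt n/2\}\le e^{-0.3n},\qquad\Pu\{|G|\le2\sqrt n\}\ge3/4 .
$$
So, after a linear transformation, there is a numerical constant $R\ge4$ such that
$$
\sigma\{\varrho\ge1\}\ge e^{-2d},\qquad\sigma\{\varrho\ge R/4\}\le4^{-d_1}.
$$
Consider the moments of the radial function of $K\cap RB_2^n$,
$$
m(q)=\Big(\int_{S^{n-1}}\min(\varrho,R)^q\,d\sigma\Big)^{1/q}.
$$
They increase with $q$ and satisfy $e^{-2}\le m(q)\le R$ for $q\ge d$. For $1\le q\le d_1$ we have $m(q)^q\le(R/4)^q+R^q4^{-d_1}$, and hence $m(q)\le R/2$.\medskip

We first choose the dimension. Let $k$ run over the integers in $[d\ell,d_1/\ell]$, so that $\sum1/k\ge\ell/9$. The total increase of $\log m$ on $[d,\infty)$ is at most $C$. Also, the sum of $1/k$ over any interval $[x/\ell,x]$ is at most $1+\log\ell$. Therefore
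$$
\sum_k\frac1k\Big(k\log\frac{m(k+2)}{m(k)}+\frac1{\log\ell}\log\frac{m(k\ell)}{m(k)}\Big)\le C .
$$
So we can fix $k$ in this range such that, with $q=k\ell$,
\begin{equation}\label{flat}
\Big(\frac{m(k+2)}{m(k)}\Big)^{k+2}\le1+\frac C\ell,\qquad\log\frac{m(q)}{m(k)}\le C\delta .
\end{equation}

Next we choose the subspace. For $E$ in the Grassmannian $G_{n,k}$, let $m_E$ be defined like $m$, with the unit sphere of $E$ in place of $S^{n-1}$. The variables $X_j=(m_E(j)/m(j))^j$ have mean $1$ under the Haar measure, and $X_k^{1+2/k}$ has mean at least $1$. Hence some $E$ satisfies
\begin{equation}\label{choice}
X_{k+2}+\frac{X_q+1}\ell\le\Big(1+\frac2\ell\Big)\Big(\frac{m_E(k)}{m(k)}\Big)^{k+2}.
\end{equation}
Put $A=K\cap RB_2^n\cap E$. In polar coordinates,
$$
\int_A|x|^{j-k}\,dx=\frac kj\,\kappa_k\,m_E(j)^j\qquad(j\ge k).
$$
By (\ref{MP}), (\ref{choice}) and (\ref{flat}),
\begin{equation}\label{LA}
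\Big(\frac{L_A}{L_{B_2^k}}\Big)^2\le\Big(\frac{m_E(k+2)}{m_E(k)}\Big)^{k+2}\le1+\frac C\ell .
\end{equation}

It remains to bound the radius of $A$. Write $x_1=\log(m_E(k)/m(k))$ and $x_2=\log(m_E(q)/m(k))$, so that $x_1\le x_2$. Inequality (\ref{choice}) gives
$$
(k+2)x_1\ge-\log(2\ell),\qquad(q-k-2)x_2\le q\log\frac{m(q)}{m(k)}+\log(2\ell).
$$
Since $k\ge\ell$, we obtain $-C\delta\le x_1\le x_2\le C\delta$.

Let $y\in A$ be a point of maximal norm. The set $(1-1/\ell)y+A/\ell$ is contained in $A$, and its points have norm at least $(1-2/\ell)|y|$. Integrating $|x|^{q-k}$ over this set, we find
$$
\big((1-2/\ell)|y|\big)^{q-k}\,\ell^{-k}\,m_E(k)^k\le m_E(q)^q .
$$
Consequently $|y|\le e^{C\delta}m(k)$. Since $m(k)\le R/2$, this is less than $R$, and by convexity $A=K\cap E$. Now (a) follows from (\ref{LA}). For (b), take the ball of radius $|y|$ in $E$ and recall that $\Vol_k(A)=\kappa_km_E(k)^k$.
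\end{proof}

\section{Projections of symmetric convex bodies}

\begin{theorem}\label{projections}
Let $K\subset\R^n$ be a symmetric convex body, $1\le d\le cn$ and $\ell=\log(n/d)$. There is a subspace $E$ of dimension $k\ge d$ such that the orthogonal projection $P_EK$ contains an ellipsoid $\mathcal E$ with
$$
\Big(\frac{\Vol_k(P_EK)}{\Vol_k(\mathcal E)}\Big)^{1/k}\le1+C\,\frac{\log\ell}\ell,
$$
and
$$
L_{P_EK}\le\Big(1+C\sqrt{\frac{\log\ell}\ell}\,\Big)L_{B_2^k}.
$$
\end{theorem}

We use two facts about an isotropic log-concave vector $X$ in $\R^j$. Its density is at most $C^j$, by \cite{KL}. By a theorem of Brazitikos and E.~Milman \cite[Theorem 1.1]{BM}, for $0<b<1$,
\begin{equation}\label{smallball}
\Pu\{|X|^2\le bj\}\le e^{-j(1-b+b\log b)/8}\le e^{-j(1-b)^2/16}.
\end{equation}

\begin{lemma}\label{vr}
Let $0<\delta\le c$ and $\delta k\ge\log(2/\delta)$. If a symmetric convex body $P\subset\R^k$ contains a centered ellipsoid $\mathcal E$ with $\Vol_k(\mathcal E)\ge e^{-\delta k}\Vol_k(P)$, then $L_P\le e^{C\sqrt\delta}L_{B_2^k}$.
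\end{lemma}

\begin{proof}
We may assume that a uniform point $X$ of $P$ has covariance $\Id$, and that $\mathcal E=\{\sum x_i^2/a_i^2\le k+2\}$ with $a_1\le\dots\le a_k$. Then
$$
L_P=\Vol_k(P)^{-1/k}\le\Vol_k(\mathcal E)^{-1/k}=L_{B_2^k}\prod_ia_i^{-1/k}.
$$
Let $X^{(j)}$ consist of the first $j$ coordinates of $X$, and put $j_0=\lceil128\delta k\rceil$. With probability at least $e^{-\delta k}$, the vector $X^{(j_0)}$ lies in the projection of $\mathcal E$. The density bound then gives
$$
\sum_{i\le j_0}\log\frac1{a_i}\le\delta k+j_0\log\big(C\sqrt{k/j_0}\big)\le C\sqrt\delta\,k .
$$

Conditionally on $X\in\mathcal E$, the mean of $|X^{(j)}|^2$ is at most $ja_j^2$. By Markov's inequality,
$$
\Pu\{|X^{(j)}|^2\le(1+\delta)a_j^2j\}\ge\tfrac\delta2e^{-\delta k}\ge e^{-2\delta k}.
$$
So (\ref{smallball}) gives $(1+\delta)a_j^2\ge1-\sqrt{32\delta k/j}$. For $j>j_0$ the right-hand side is at least $1/2$, and therefore $\log(1/a_j)\le\delta+\sqrt{32\delta k/j}$. The sum of these bounds is at most $C\sqrt\delta\,k$.
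\end{proof}

\noindent\emph{Proof of Theorem~\ref{projections}.}
Apply Theorem~\ref{main} to the polar body $K^\circ$. The polar of $K^\circ\cap E$ within $E$ is $P_EK$. It contains the polar of the ellipsoid in part (b), and the Blaschke--Santal\'o inequality gives the first estimate. The proof of Theorem~\ref{main} produces $k\ge\ell$, so Lemma~\ref{vr} applies with $\delta=C\ell^{-1}\log\ell$ and gives the second.
\hfill$\Box$

\section{Polytopes with few facets}

\begin{theorem}\label{facets}
Let $P\subset\R^k$ be a $k$-dimensional polytope with at most $m$ facets, where $k\ge C\log^2m$. Then
$$
L_P\ge\Big(1+\frac c{\log(em/k)}\Big)L_{B_2^k}.
$$
\end{theorem}

\begin{proof}
We may assume that a uniform point $X$ of $P$ is centered with covariance $\Id$. Its relative entropy with respect to $\gamma$ is
$$
\Delta=k\log\big(\sqrt{2\pi e}\,L_P\big).
$$
Fix $0<\eta\le1/6$. Let $p$ be the nearest point map onto $(1-\eta)P$, and $r(x)=x-p(x)$. For almost every $x$, the derivative $Dr(x)$ is the orthogonal projection $\Pi_x$ onto the span of the normal cone at $p(x)$, and $r(x)$ lies in this span. Write $j(x)$ for the rank of $\Pi_x$, and $\bar\jmath=\E j(X)$. A span of dimension $j$ is generated by $j$ facet normals, so there are at most $\binom mj$ of them.

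The map $x\mapsto\frac12p(x)+\frac12(1-\eta)x$ is injective and sends $P$ into $(1-\eta)P$. Its Jacobian is $(1-\eta/2)^{k-j}((1-\eta)/2)^j$. Comparing volumes and using Jensen's inequality, we get
\begin{equation}\label{many}
\bar\jmath\,\log\frac{2-\eta}{1-\eta}\ge k\log\frac{1-\eta/2}{1-\eta},\qquad\text{and so}\qquad\bar\jmath\ge\frac{\eta k}3 .
\end{equation}

The map $x\mapsto x+r(x)$ is injective with Jacobian $2^j$, so it increases the entropy of $X$ by $\bar\jmath\log2$. The image of $X$ has non-negative relative entropy with respect to $\gamma$. This means that
$$
\Delta\ge\bar\jmath\log2-\E\langle r(X),X\rangle-\tfrac12\E|r(X)|^2 .
$$
For $x\in P$ the point $(1-\eta)x$ lies in $(1-\eta)P$, which gives $|r(x)|^2\le\eta\langle r(x),x\rangle$. Together with $\langle r(x),x\rangle\le|r(x)|\,|\Pi_xx|$, this yields $\langle r(x),x\rangle\le\eta|\Pi_xx|^2$. Hence
\begin{equation}\label{gain}
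\Delta\ge\bar\jmath\log2-\tfrac32\eta\,\E|\Pi_XX|^2 .
\end{equation}

Let $U(x)=\frac14|\Pi_xx|^2-j(x)\log(e^3m/j(x))$. Summing over the possible spans,
$$
\int e^U\,d\gamma\le\sum_{j\ge0}\binom mj2^{j/2}\Big(\frac j{e^3m}\Big)^j\le2 .
$$
By the Donsker--Varadhan inequality and the concavity of $j\log(e^3m/j)$,
$$
\E|\Pi_XX|^2\le4\Big(\Delta+1+\bar\jmath\log\frac{e^3m}{\bar\jmath}\Big).
$$
Combining this with (\ref{many}) and (\ref{gain}),
$$
(1+6\eta)\Delta\ge\bar\jmath\Big(\log2-6\eta\log\frac{3e^3m}{\eta k}\Big)-6\eta .
$$
Take $\eta=c/\log(em/k)$, with $c$ so small that the bracket is at least $1/2$. For $k\ge72$ we get $\Delta\ge\eta k/24$, that is, $\sqrt{2\pi e}\,L_P\ge e^{\eta/24}$. By Stirling's formula, $\sqrt{2\pi e}\,L_{B_2^k}\le(Ck)^{1/2k}$. This is at most $e^{\eta/48}$ when $k\ge C\log^2m$.
\end{proof}

\begin{corollary}\label{optimal}
Let $k(n,\varepsilon)$ be the largest integer with the following property: every convex body in $\R^n$ with the origin in its interior has a central section, of some dimension $k\ge k(n,\varepsilon)$, whose isotropy constant is at most $(1+\varepsilon)L_{B_2^k}$. For $0<\varepsilon\le c$ and $n\ge n_0(\varepsilon)$,
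$$
e^{-C/\varepsilon}\,n\le k(n,\varepsilon)\le e^{-c/\varepsilon}\,n .
$$
\end{corollary}

\begin{proof}
The lower bound is Theorem~\ref{main} with $d=e^{-C/\varepsilon}n$. Every section of the cube $B_\infty^n$ has at most $2n$ facets. By Theorem~\ref{facets}, a section of dimension $k$ with the stated property has either $k\le C\log^2(2n)$ or $k\le2en\,e^{-c/\varepsilon}$. This gives the upper bound, after decreasing $c$.
\end{proof}

\end{document}
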